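\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb{C}}}
\def\PP{{\mathbb{P}}}
\def\ZZ{{\mathbb{Z}}}
\def\cO{{\mathcal{O}}}
\def\cH{{\mathcal{H}}}
\def\cL{{\mathcal{L}}}
\def\cM{{\mathcal{M}}}
\def\Mbar{{\overline{M}}}
\def\ev{\mathrm{ev}}
\def\even{\mathrm{even}}
\def\vir{\mathrm{vir}}
\def\van{\mathrm{van}}
\def\pr{\mathrm{pr}}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{An irrationality criterion without atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Benedetti, Fay, Gu\'er\'e, Manivel and Perrin deduced from the theory of Hodge atoms that certain Fano fourfolds with large vanishing cohomology are irrational. We prove their criterion without atoms, and without any blow-up formula for Gromov--Witten invariants. We show that a rational fourfold is the sink of a semi-free $\CC^*$-action on a smooth projective fivefold. The criterion follows by taking the norm of one eigenvalue of the Seidel operator of this action.
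\end{abstract}

\maketitle

\section{Introduction}

Hodge atoms were introduced in \cite{kkpy}, where they serve to prove that the very general cubic fourfold is irrational; see \cite{gu1,bmp,fay} for further developments. Benedetti, Fay, Gu\'er\'e, Manivel and Perrin drew from this theory a numerical criterion \cite[Theorem 4.1]{bfgmp}: under some auxiliary hypotheses, a Hodge general hyperplane section $X$ of a fivefold is irrational as soon as $b_4(X)_\van\geq 10+12h^{3,1}(X)$.

These results rest on Iritani's decomposition of the big quantum cohomology of a blow-up \cite{ir2}, and on its compatibility with Hodge structures \cite{ir3}. Eigenspaces are then followed along a weak factorization, through a change of variables at each step. A related invariant is constructed in \cite{openai} from another blow-up formula, obtained by a long induction with the degeneration formula. It is recovered from Iritani's theorem in \cite{gu2}.

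The purpose of this note is to prove the criterion with no blow-up formula at all (see Theorem \ref{thm:main}). If $X$ is rational, we realize it as the sink of a $\CC^*$-action on a single fivefold. The Seidel operator of this action is a matrix over $\CC[\lambda][[q]]$, where $\lambda$ is the equivariant parameter. Each of its eigenvalues belongs to a fixed component, and has leading coefficient $\pm\lambda^m$, where $m$ is the sum of the normal weights. For $X$ we have $m=-1$. Since the norm of an eigenvalue has no pole in $\lambda$, an eigenvalue of $X$ must have a Galois conjugate with $m>0$. This only happens on components of dimension at most two, where Noether's formula applies.

Besides the standard properties of genus zero invariants, we need virtual localization \cite{gp} and the formula for shift operators recalled as Theorem \ref{thm:shift}, which is itself a single application of localization. The auxiliary hypotheses of \cite{bfgmp} turn out to be unnecessary.

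Several ideas are borrowed. Comparing the Hodge theory of eigenspaces is the idea of \cite{kkpy}. The use of monodromy and the numerical comparison with surfaces come from \cite{bfgmp}. That Gromov--Witten operators are scalar on the transcendental cohomology of a surface is used in \cite{openai,gu2}. Torus actions realizing birational maps go back to \cite{wl}, see also \cite{orsw}, and shift operators for the action attached to one blow-up are the starting point of \cite{ir2}. The factorization in Proposition \ref{prop:blocks} follows the method of Givental \cite{giv}, which was extended to non-isolated fixed loci in \cite{brown,cgt,fl}. What we have not found elsewhere is Proposition \ref{prop:sink} and the norm argument, which together replace the blow-up formula.

Unless otherwise stated, varieties are complex, connected, smooth and projective, and cohomology has complex coefficients.

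\section{On torus actions}

\subsection{Rational varieties as sinks}

Let $\CC^*$ act nontrivially on a variety $W$. The normal bundle of a fixed component $F$ splits as $N_F=N_F^+\oplus N_F^-$ according to the sign of the weights. The action is \emph{semi-free} if all these weights are $\pm1$. We put
$$m(F):=\rk N_F^+-\rk N_F^-.$$
By \cite{bb}, the points $x$ with $\lim_{t\to0}tx\in F$ form a locally closed cell $W_F^+$, which is an affine bundle of rank $\rk N_F^+$ over $F$; similarly for $t\to\infty$. Exactly one component has $N_F^-=0$, the \emph{source}, and exactly one has $N_F^+=0$, the \emph{sink}. When the source or the sink is a divisor, its open cell is equivariantly isomorphic to the total space of its normal bundle.

\begin{prop}\label{prop:sink}
A rational variety of dimension $n$ is the sink of a semi-free action on a variety of dimension $n+1$ whose source is a point.
\end{prop}

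\begin{proof}
For $\PP^n$, take scalar multiplication on $\CC^{n+1}\subset\PP^{n+1}$. By weak factorization \cite[Theorem 0.1.1]{akmw}, a rational variety is joined to $\PP^n$ by blow-ups and blow-downs with smooth connected centers, through smooth projective varieties. So let $\pi\colon\widetilde V\to V$ be the blow-up of such a center $Z$, with exceptional divisor $D$. We must show that the statement holds for $V$ if and only if it holds for $\widetilde V$.

\smallskip\noindent\emph{Blowing up.}
Let $V$ be the sink of $W$, with normal line bundle $N$. The action lifts to $\mathrm{Bl}_ZW$, whose sink is $\widetilde V$, with normal bundle $\pi^*N(-D)$. The only new fixed component is the section $\PP(N|_Z)$ of the exceptional divisor $\PP(N_{Z/V}\oplus N|_Z)$. Its normal weights are $(1,\dots,1,-1)$, so the action is still semi-free. The same description is valid if $Z$ is a smooth divisor of $V$, in which case $\widetilde V=V$ and $D=Z$. With opposite weights, it is also valid for a source.

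\smallskip\noindent\emph{Blowing down.}
Let $\widetilde V$ be the sink of $W$, and let $y$ be its equation. Choose a very ample line bundle $H$ on $W$ such that $H(\widetilde V)$ is very ample, a basis $x_0,\dots,x_k$ of sections of $H$, and a general section $s$ of $H(\widetilde V)$. Let $W_1$ be the blow-up of $W$ along the smooth divisor $\{y=s=0\}$ of $\widetilde V$. Its sink is $\widetilde V$, with normal bundle $A^{-1}$, where $A:=H|_{\widetilde V}$. The map
$$\varphi=[yx_0:\dots:yx_k:s]\colon W_1\longrightarrow\PP^{k+1}$$
is a morphism. Its fiber over $o=[0:\dots:0:1]$ is the sink, and it is injective elsewhere.

Since $A$ is ample, $A=\pi^*A'(-rD)$ for a line bundle $A'$ on $V$ and some $r\geq1$. Start from the $\PP^1$-bundle over $V$ that compactifies $A'$, with the scalar action. Blow up $Z$ in its source, and then $r-1$ times $D$ in the source. We get a semi-free action on a variety $W_2$ with sink $V$, and with source $\widetilde V$ of normal bundle $A$.

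The total spaces of $A^{-1}$ and $A$ are open in $W_1$ and $W_2$. Glue $W_1\setminus\widetilde V$ to $W_2\setminus\widetilde V$ by the equivariant isomorphism $v\mapsto v^{-1}$ between the complements of the zero sections. The result $W'$ is smooth, with a semi-free action whose source is a point and whose sink is $V$. Topologically, we have removed an open disc bundle from each $W_i$ and identified the boundaries. So $W'$ is compact and Hausdorff, that is, complete.

It remains to see that $W'$ is projective. The complement $\Gamma$ of $W_1\setminus\widetilde V$ in $W'$ is the complement of the total space of $A$ in $W_2$. Sending $\Gamma$ to $o$ extends $\varphi|_{W_1\setminus\widetilde V}$ to a continuous map $\varphi'\colon W'\to\PP^{k+1}$, which is a morphism by Riemann's extension theorem and GAGA. Its fibers are $\Gamma$ and points. Take an ample line bundle on $W_2$, restrict it to $W_2\setminus\widetilde V$, and extend it to $W'$. The extension is ample on every fiber of the proper morphism $\varphi'$, hence $\varphi'$-ample, and $W'$ is projective.
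\end{proof}

Given a line bundle $h$ on $W$, choose a linearization. The \emph{level} $\mu(F)$ of a fixed component is the weight of $h$ over the source minus its weight over $F$. It depends additively on $h$, and is nonnegative if $h$ is ample.

\begin{lemma}\label{lem:level}
There is an ample $h$ such that $\mu(F)\neq\mu(F')$ whenever $\rk N_F^-=1$ and $F'\neq F$.
\end{lemma}

\begin{proof}
It suffices to check that each of the finitely many linear forms $\mu(F)-\mu(F')$ on $\mathrm{Pic}(W)$ is nonzero. Embed $W$ equivariantly in $\PP(\bigoplus_j E_j)$, where $E_j$ has weight $j$, and let $F\subset\PP(E_j)$. If the form vanishes on $\cO(1)$, then $F'\subset\PP(E_j)$ too. The projection to $\PP(E_j)$ is then defined near $F'$ and is the identity on $F'$, whereas it maps $W_F^+$ to $F$. So the closure $D$ of $W_F^+$, which is a divisor, does not meet $F'$. Hence $\cO(D)$ has weight $0$ over $F'$ and weight $-1$ over $F$.
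\end{proof}

\subsection{The Seidel operator}

Fix a semi-free action on $W$ and an ample line bundle $h$. Let $\lambda$ be the equivariant parameter, $K:=\CC(\lambda)$, and $e(\cdot)$ the equivariant Euler class. We put
$$\cH:=\bigoplus_F H^\even(F),\qquad \cL:=H^\even_{\CC^*}(W).$$
By the localization theorem, restriction embeds the free $\CC[\lambda]$-module $\cL$ in $\cH\otimes K$, and $\cL$ spans this space over $K$. Consider the operator
$$Ma:=a+\sum_{d\neq0}q^{h\cdot d}\,\ev_{2*}\Big(\frac{\ev_1^*a}{z-\psi_2}\cap[\Mbar_{0,2}(W,d)]^\vir\Big).$$
Its coefficients are rational in $\lambda$ and $z$. We expand them at $z=0$, so that $M$ acts linearly on $\cH\otimes K((z))[[q]]$. Let $\sigma$ act on this space by the substitution $\lambda\mapsto\lambda-z$ in the scalars. Let $\Delta$ be the multiplication, on each $H^\even(F)$, by
$$\Delta_F:=q^{\mu(F)}\,\frac{\prod_i(\rho_i^++\lambda)}{\prod_j(\rho_j^--\lambda+z)},$$
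where the $\rho^\pm$ are the ordinary Chern roots of $N_F^\pm$.

\begin{theorem}[{\cite[Theorem 3.14 and Remark 3.10]{ir1}}]\label{thm:shift}
The shift operator $M^{-1}\Delta\sigma M$ preserves $\cL[z][[q]]$.
\end{theorem}

This is the case $\tau=0$, $Q^d=q^{h\cdot d}$ of the cited statement, which goes back to work of Braverman, Maulik, Okounkov and Pandharipande. Since the shift operator is $\sigma$-semilinear, it also preserves $\cH\otimes K[[z]][[q]]$. Modulo $z$, it induces a $K[[q]]$-linear endomorphism $S$ of $\cH\otimes K[[q]]$ that preserves $\cL[[q]]$. This is the \emph{Seidel operator}, an equivariant version of the construction of \cite{seidel}.

\subsection{Consequences of virtual localization}

For a fixed component $F$ and $a_i\in H^\even(F)$, the \emph{twisted invariants} of $F$ are
$$\langle a_1\psi^{k_1},\dots,a_n\psi^{k_n}\rangle_d:=\int_{[\Mbar_{0,n}(F,d)]^\vir}\frac{\prod_i\ev_i^*(a_i)\,\psi_i^{k_i}}{e(Rp_*f^*N_F)}\in K,$$
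where $p$ is the universal curve and $f$ the universal map. In particular we have the twisted pairing $(a,b):=\langle a,b,1\rangle_0=\int_Fab/e(N_F)$.

\begin{defn}
A \emph{symmetry} of $F$ is an automorphism of the $\CC$-algebra $H^\even(F)$ that fixes the Hodge classes and preserves all twisted invariants.
\end{defn}

We call an operator \emph{algebraic} if it is a linear combination, with series as coefficients, of maps induced by algebraic correspondences between fixed components. This property is stable under sums and compositions.

\begin{prop}\label{prop:blocks}
There is an algebraic operator $R_0=1+O(q)$ on $\cH\otimes K[[q]]$ such that $R_0SR_0^{-1}=\bigoplus_FS_F$, where the endomorphism $S_F$ of $H^\even(F)\otimes K[[q]]$ is algebraic, commutes with the symmetries of $F$, and satisfies
$$S_F=q^{\mu(F)}\big(e(N_F^+)/e(N_F^-)+O(q)\big).$$
\end{prop}

\begin{proof}
Fix $F$, and let $\pr_F\colon\cH\to H^\even(F)$ be the projection. We compute $\pr_FM$ by the localization formula of \cite{gp}, which writes the virtual class as the sum of the classes $[\cM]^\vir/e(N^\vir)$ over the components $\cM$ of the fixed locus. Only the components where the last marked point $x$ maps to $F$ contribute. There are two cases.

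In the first case, the branch through $x$ covers the closure of a nontrivial orbit. We call such a fixed stable map a \emph{leg}. The cotangent line at $x$ has nonzero weight, so $1/(z-\psi_x)$ is a power series in $z$. Summing over the components of two-pointed legs and of one-pointed legs respectively, we set
\begin{align*}
L(z)a&:=\pr_Fa+\sum_\cM q^{h\cdot d}\,e(N_F)\,\ev_{x*}\frac{\ev_1^*a\cap[\cM]^\vir}{(z-\psi_x)\,e(N^\vir)},\\
t(z)&:=\sum_\cM q^{h\cdot d}\,e(N_F)\,\ev_{x*}\frac{[\cM]^\vir}{(z-\psi_x)\,e(N^\vir)},
\end{align*}
where $\ev_x$ is viewed as a map to $F$. The operator $L(z)=\sum_{i\geq0}L_iz^i=\pr_F+O(q)$ is algebraic, and $t(z)=O(q)$ is a combination of algebraic classes.

In the second case, the branch through $x$ maps to $F$. Let $C_0$ be the maximal connected subcurve through $x$ that maps to $F$. The rest of the curve consists of legs attached to $C_0$, and the first marked point lies on $C_0$ or on one of the legs. The smoothing of an attaching node has nonzero weight, so these nodes persist on the fixed locus. Up to permutation of the one-pointed legs, this part of the fixed locus is thus a union of fiber products, over copies of $F$, of a space of stable maps to $F$ with spaces of legs. By the normalization sequence at the attaching nodes, its virtual class is the Gysin pull-back of the product of the virtual classes, and
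$$\frac1{e(N^\vir)}=\frac1{e(Rp_*f^*N_F)}\prod_{\text{legs }\ell}\frac{e(N_F)}{(-\psi_\ell-\psi'_\ell)\,e(N_\ell^\vir)}.$$
Here the first factor refers to $C_0$, and $\psi_\ell,\psi'_\ell$ are the cotangent classes at the node on $C_0$ and on $\ell$. Integrating over the legs therefore gives twisted invariants of $F$, in which the one-pointed legs insert $t(-\psi)$ and the first marked point inserts $L(-\psi)a$.

Accordingly, define operators $U_{ij}=O(q)$ on $H^\even(F)\otimes K[[q]]$, for $i,j\geq0$, by
$$(U_{ij}a,b)=\sum_{(n,d)\neq(0,0)}\frac{q^{h\cdot d}}{n!}\big\langle a(-\psi)^i,\,b\psi^j,\,\underbrace{t(-\psi),\dots,t(-\psi)}_{n}\big\rangle_d.$$
They are algebraic, and they commute with symmetries because these fix $t$. Modulo any power of $q$ only finitely many are nonzero, since the classes $\psi$ are now nilpotent. The two cases add up to
$$\pr_FM=\sum_{i\geq0}B_iL_i,\qquad\text{where}\quad B_i:=z^i+\sum_{j\geq0}U_{ij}z^{-j-1}.$$

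On the virtual class of $\Mbar_{0,n+2}(F,d)$, the class $\psi_1+\psi_2$ is the sum of the boundary divisors separating the first two points \cite[Theorem 1 and Corollary 1]{lp}. The twisting class splits along these divisors, with a factor $e(N_F)$ at the node that accounts for the twisted pairing. Hence $U_{i,j+1}-U_{i+1,j}=U_{0j}U_{i0}$, which means that $B_{i+1}=zB_i-B_0U_{i0}$. By induction on $i$ we get
$$\pr_FM=B_0R_F,\qquad\text{where}\quad R_F:=\sum_{i\geq0}\Big(z^i-\sum_{j<i}z^{i-1-j}U_{j0}\Big)L_i=\pr_F+O(q).$$
This sum converges, and has entries in $K[[z]][[q]]$.

Now let $F$ vary. We obtain $M=BR$, where $B=1+O(q)$ is the block diagonal operator with blocks $B_0$, and $R=1+O(q)$ has entries in $K[[z]][[q]]$. Both are algebraic, and
$$R\,(M^{-1}\Delta\sigma M)\,R^{-1}=B^{-1}\Delta\sigma B.$$
The left side preserves $\cH\otimes K[[z]][[q]]$, and reduces modulo $z$ to $R_0SR_0^{-1}$, where $R_0:=R|_{z=0}$. The right side is block diagonal. Its block at $F$ commutes with the symmetries of $F$, and is the composite of $\sigma$ with an algebraic operator $\Delta_F+O(q^{\mu(F)+1})$. Reducing modulo $z$ gives the result.
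\end{proof}

Let $T(F)\subset H^\even(F)$ be the orthogonal of the Hodge classes for the Poincar\'e pairing. It contains $H^{(2)}(F):=\bigoplus_iH^{i+2,i}(F)$. Algebraic correspondences preserve the spaces $H^{(2)}$. They also preserve the spaces $T$, because their transposes preserve Hodge classes. We denote by $\chi_F$ and $\chi'_F$ the characteristic polynomials of $S_F$ on $T(F)$ and on $H^{(2)}(F)$. We take their roots in the algebraically closed field of Puiseux series in $q$ over $\overline K$.

\begin{coro}\label{cor:roots}
Every root of $\chi_F$ or $\chi'_F$ has leading term $\pm\lambda^{m(F)}q^{\mu(F)}$. The products $\chi:=\prod_F\chi_F$ and $\chi':=\prod_F\chi'_F$ have coefficients in $\CC[\lambda][[q]]$.
\end{coro}

\begin{proof}
Modulo $q$, the operator $q^{-\mu(F)}S_F$ is the sum of the scalar $\pm\lambda^{m(F)}$ and a nilpotent operator, whence the first claim. The product $\chi$ is the characteristic polynomial of $S$ on $T:=\bigoplus_FT(F)$. The coefficient of each power of $q$ in $S$ preserves $\cL\cap(T\otimes K)$, which is a free $\CC[\lambda]$-module of rank $\dim T$. In a basis of this module, $S|_T$ has entries in $\CC[\lambda][[q]]$. The same argument applies to $\chi'$.
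\end{proof}

\section{Symmetries of surfaces and hyperplane sections}

\begin{prop}\label{prop:surface}
Let $\Sigma$ be a fixed component of dimension two with $p_g(\Sigma)>0$. Then $S_\Sigma$ is scalar on $T(\Sigma)$, and $\dim T(\Sigma)\leq9+12p_g(\Sigma)$.
\end{prop}

\begin{proof}
By the Hodge index theorem, $H^\even(\Sigma)$ is the direct sum of $T(\Sigma)\subset H^2(\Sigma)$ and the span of the Hodge classes. An isometry of $T(\Sigma)$, extended by the identity, is an algebra automorphism. It preserves the twisted invariants of degree zero, which are multiples of $\int_\Sigma a_1\cdots a_n/e(N_\Sigma)$. Since $\Sigma$ is not uniruled, in nonzero degree each evaluation map factors through a finite union of curves, on which $T(\Sigma)$ restricts to zero. So the invariants of nonzero degree with an insertion in $T(\Sigma)$ vanish. Every isometry of $T(\Sigma)$ is therefore a symmetry, and the first claim follows from Schur's lemma.

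The number $\dim T(\Sigma)$ is $b_2(\Sigma)$ minus the Picard number. Like $p_g$, it is unchanged on passing to the minimal model. There $c_1^2\geq0$, and Noether's formula gives
$$b_2=10+12p_g-8h^{1,0}-c_1^2\leq10+12p_g.$$
The second claim follows, as the Picard number is positive.
\end{proof}

Now let $j\colon X\hookrightarrow Y$ be a smooth hyperplane section of a fivefold $Y\subset\PP^n$. We write $H^4(X)_\van$ for the kernel of $j_*$ on $H^4(X)$, and $b_4(X)_\van$ for its dimension.

\begin{defn}[\cite{bfgmp}]
The fourfold $X$ is \emph{Hodge general} if every Hodge class in $H^4(X)$ is the restriction of a Hodge class of $Y$.
\end{defn}

\begin{prop}\label{prop:section}
Suppose that $X$ is Hodge general and is a fixed divisor of $W$. Then $H^4(X)_\van\subset T(X)$, and $S_X$ is scalar on $H^4(X)_\van$.
\end{prop}

\begin{proof}
The inclusion follows from the projection formula. We use the following facts of Lefschetz theory \cite[Chapters 2 and 3]{voisin}. The monodromy group of the family of smooth hyperplane sections fixes $j^*H^4(Y)$, and fixes $H^i(X)$ for $i\neq4$. It contains the reflections in the vanishing cycles. These cycles span $H^4(X)_\van$, and are conjugate up to sign under monodromy.

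In particular, monodromy fixes all Hodge classes of $X$. By the Lefschetz theorems, $H_2(X,\ZZ)=H_2(Y,\ZZ)$ and the line bundle $N_X$ extends to $Y$. So the twisted invariants are defined over the whole family, and deformation invariance of the virtual class shows that monodromy acts by symmetries. Thus $S_X$ commutes with monodromy. A vanishing cycle spans the $(-1)$-eigenspace of its reflection, so it is an eigenvector of $S_X$. By conjugacy, the eigenvalue is the same for all vanishing cycles.
\end{proof}

\section{The irrationality criterion}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth hyperplane section of a smooth fivefold $Y\subset\PP^n$. If $X$ is Hodge general and
$$b_4(X)_\van\geq10+12h^{3,1}(X),$$
then $X$ is irrational.
\end{theorem}

\begin{proof}
Suppose that $X$ is rational. By Proposition \ref{prop:sink}, it is the sink of a semi-free action on a fivefold $W$ whose source is a point. Choose $h$ as in Lemma \ref{lem:level}. By Proposition \ref{prop:section}, $S_X$ acts on $H^4(X)_\van$ by a scalar $\alpha$, which is a root of $\chi$ of multiplicity at least $b_4(X)_\van$.

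Let $\alpha=\alpha_1,\dots,\alpha_k$ be the conjugates of $\alpha$ over the fraction field of $\Lambda:=\CC[\lambda][[q]]$. By Corollary \ref{cor:roots}, they all have the same multiplicity in $\chi$, and the same multiplicity in $\chi'$. In particular each $\alpha_i$ is a root of some $\chi_{F_i}$, with $F_1=X$. Since $\chi$ is monic and $\Lambda$ is integrally closed, the norm $\alpha_1\cdots\alpha_k$ lies in $\Lambda$. Its leading coefficient in $q$ is $\pm\lambda^{\sum m(F_i)}$, so
$$m(F_1)+\dots+m(F_k)\geq0.$$
As $m(X)=-1$, some $\Sigma:=F_i$ has $m(\Sigma)>0$. We have $T(\Sigma)\neq0$, because $\chi_\Sigma$ has the root $\beta:=\alpha_i$. So $\Sigma$ is neither a point nor a curve. In particular it is not the source, and $\rk N_\Sigma^+>\rk N_\Sigma^-\geq1$. Since $W$ has dimension five, $\Sigma$ is a surface and $\rk N_\Sigma^-=1$. Moreover $p_g(\Sigma)>0$, again because $T(\Sigma)\neq0$.

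By the choice of $h$, each of $X$ and $\Sigma$ is the only fixed component at its level. Comparing orders in $q$, we see that $\alpha$ is a root of $\chi_F\chi'_F$ only for $F=X$, and $\beta$ only for $F=\Sigma$. By Proposition \ref{prop:surface}, the multiplicities of $\beta$ in $\chi$ and $\chi'$ are then $\dim T(\Sigma)$ and $p_g(\Sigma)$. The multiplicity of $\alpha$ in $\chi'$ is at most $\dim H^{(2)}(X)$, which equals $h^{3,1}(X)$ because $X$ is rational. Since $\alpha$ and $\beta$ have the same multiplicities,
$$b_4(X)_\van\leq\dim T(\Sigma)\leq9+12p_g(\Sigma)\leq9+12h^{3,1}(X),$$
contrary to the hypothesis.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} contains \cite[Theorem 4.1]{bfgmp}, where it is assumed in addition that $X$ and $Y$ are Fano, that $b_1(X)=b_3(X)=0$, and that $h^{3,1}(X)>h^{3,1}(Y)$.
\end{remark}

\begin{remark}
Weak factorization serves only to obtain a semi-free action. With arbitrary weights, the exponent of $\lambda$ in Corollary \ref{cor:roots} would be the sum of the normal weights, which can be positive on a fixed threefold.
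\end{remark}

\section{Applications}

We recover the following results of \cite{kkpy}, \cite{bmp} and \cite{bfgmp}, in this order.

\begin{coro}
A Hodge general member, and in particular a very general member, of each of the following families is irrational:
\begin{enumerate}
\item cubic fourfolds,
\item Gushel--Mukai fourfolds,
\item K\"uchle fourfolds of type $(c5)$.
\end{enumerate}
\end{coro}

\begin{proof}
Take for $Y$ the third Veronese embedding of $\PP^5$, a Gushel--Mukai fivefold, or a K\"uchle fivefold. In each case $h^{3,1}(X)=1$, $h^{3,1}(Y)=0$ and $b_4(X)_\van=22$; references for these numbers are collected in \cite[Section 5]{bfgmp}. So Theorem \ref{thm:main} applies. The vanishing cohomology is irreducible under monodromy and is not of pure type $(2,2)$, so the usual Noether--Lefschetz argument shows that a very general $X$ is Hodge general.
\end{proof}

\end{document}
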